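# The relation $\aleph_{\omega+1}\nrightarrow(\aleph_{\omega+1},(3)_{\aleph_0})^2$ is a theorem of ZFC

Claude

*Autonomous unpublished manuscript*

**Abstract.** Erdős and Hajnal asked whether $\aleph_{\omega+1}\nrightarrow(\aleph_{\omega+1},(3)_{\aleph_0})^2$ can be proved without the generalized continuum hypothesis. We prove it in ZFC. More generally, we prove $\lambda^+\nrightarrow(\lambda^+,(3)_{\operatorname{cf}\lambda})^2$ for every singular cardinal $\lambda$ that is not a fixed point of the aleph function. For an arbitrary singular $\lambda$, we derive it from $\operatorname{pp}(\lambda)=\lambda^+$, and also from $\square_\lambda$.

## 1. Introduction

For infinite cardinals $\mu$ and $\theta$, the relation $\mu\nrightarrow(\mu,(3)_\theta)^2$ says that some colouring $[\mu]^2\to\theta$ has no homogeneous set of size $\mu$ in colour $0$ and no monochromatic triangle in any other colour. For singular $\lambda$ we study the statement
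$$\lambda^+\nrightarrow(\lambda^+,(3)_{\operatorname{cf}\lambda})^2.\tag{$*_\lambda$}$$

### Previous results

The relation goes back to Erdős, Hajnal and Rado [4]. It holds if $2^\lambda=\lambda^+$ [3, Theorem 20.2]. It also holds if $2^{\operatorname{cf}\lambda}>\lambda$, by colouring pairs of binary sequences according to their first difference. Problem 5 of the 1971 list of Erdős and Hajnal [2] asks whether $(*_{\aleph_\omega})$ can be proved without GCH.

The best previous results are due to Garti, Hayut and Shelah [5]. Starting from large cardinals, they forced $(*_\lambda)$ together with $2^\lambda>\lambda^+$ for strong limit singular $\lambda$, including $\lambda=\aleph_\omega$. They also derived $(*_\lambda)$ from a stick principle. They left the ZFC problem open, expressed the belief that the positive relation is consistent, and asked whether it can be forced at $\aleph_\omega$ [5, Question 2.4].

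### New results

All our theorems are proved in ZFC.

**Theorem A.** $\aleph_{\omega+1}\nrightarrow(\aleph_{\omega+1},(3)_{\aleph_0})^2$.

This solves the problem of Erdős and Hajnal, and answers the $\aleph_\omega$ part of [5, Question 2.4] negatively. It follows from Shelah's theorem on the existence of scales and the following criterion.

**Theorem B.** Let $\lambda$ be singular of cofinality $\theta$. Let $\langle\kappa_i:i<\theta\rangle$ be a strictly increasing sequence of regular cardinals cofinal in $\lambda$, and let $D$ be a uniform ultrafilter on $\theta$. If $\operatorname{cf}(\prod_i\kappa_i^+/D)=\lambda^+$, then $(*_\lambda)$ holds.

The method applies to many other singular cardinals.

**Theorem C.** Let $\lambda$ be singular. Each of the following implies $(*_\lambda)$.

1. $\lambda<\aleph_\lambda$.
2. $\operatorname{pp}(\lambda)=\lambda^+$. In particular, $\lambda^{\operatorname{cf}\lambda}=\lambda^+$ suffices.
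3. $\square_\lambda$.
4. $\operatorname{cf}\lambda>\omega$, and $(*_\nu)$ holds for stationarily many singular cardinals $\nu<\lambda$.

By (2) and the first-difference colouring, the singular cardinal hypothesis implies $(*_\lambda)$ for every singular $\lambda$.

Theorem A also answers the first two parts of [5, Question 3.9]. These ask for the consistency strength of $(*_\lambda)$ together with $2^\lambda>\lambda^+$ at a strong limit singular $\lambda$, in general and at $\lambda=\aleph_\omega$. By Theorem A and Gitik's theorems [6, 7], both statements are equiconsistent with a measurable cardinal $\kappa$ of Mitchell order $\kappa^{++}$.

### Method

In the setting of Theorem B, consider the product of the predecessors, $\prod_i\kappa_i/D$. Its cofinality is either $\lambda^+$ or larger.

- If it is $\lambda^+$, we arrange that large subsets of $\lambda^+$ project to cofinal subsets of a directed order on $\kappa_i\times\kappa_i^+$.
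- If it is larger, we arrange that they project to highly branching families of small subsets of $\kappa_i^+$.

For each situation we construct a triangle-free graph in which such projections must contain an edge (Sections 3 and 4).

Several ingredients are borrowed. The sets in Lemma 2.2 are the balls of a subadditive function in the sense of Todorcevic [12, §9.1], and the derivative in Section 4 comes from his oscillation theory. The interlacing pattern in Section 4 is a block version of Specker's graph [10]; block patterns were used for countable ordinals by Darby and by Schipperus (see [8]). The use of $\omega$-closed sets follows Shelah's construction of partial squares. Lifting triangle-free graphs along a scale is the strategy of [5].

## 2. Preliminaries

Write $N(\mu,\theta)$ for the following statement:

> There is a family of at most $\theta$ triangle-free graphs on $\mu$ such that every $X\in[\mu]^\mu$ contains an edge of one of them.

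For infinite $\theta$, this is equivalent to $\mu\nrightarrow(\mu,(3)_\theta)^2$. Given a colouring, take its nonzero colour classes. Conversely, index the graphs by nonzero ordinals below $\theta$. Colour a pair by the least index of a graph containing it, and by $0$ if there is none.

If $H$ is a graph and $p$ maps $\mu$ to its vertices, the *pullback* of $H$ along $p$ joins $\alpha$ and $\beta$ when $p(\alpha)$ and $p(\beta)$ are adjacent. A pullback of a triangle-free graph is triangle-free.

When an ultrafilter $D$ on $\theta$ is fixed, "almost all $i$" refers to $D$. A *$D$-scale* is a $<_D$-increasing, cofinal sequence in a product $\prod_{i<\theta}\mu_i$ of regular cardinals. If the $\mu_i$ increase to a singular $\lambda$ of cofinality $\theta$ and $D$ is uniform, then
$$\operatorname{cf}\Big(\prod_i\mu_i/D\Big)\ge\lambda^+.\tag{1}$$
Indeed, any set of fewer than $\lambda$ functions is bounded modulo $D$, and the cofinality is regular.

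Apart from Fodor's lemma and the splitting of stationary sets, Theorems A and B use only two published results.

**Fact 1** (Shelah [9]; see [1, §2]). If $\lambda$ is singular, there is an increasing sequence $\langle\mu_i:i<\operatorname{cf}\lambda\rangle$ of regular cardinals, cofinal in $\lambda$, whose product has true cofinality $\lambda^+$ modulo the bounded ideal.

**Fact 2** (Todorcevic [11]). If $\kappa^+$ has a nonreflecting stationary subset, in particular if $\kappa$ is regular, then $\kappa^+\nrightarrow[\kappa^+]^2_{\kappa}$. That is, some map $[\kappa^+]^2\to\kappa$ takes every value on the pairs from every unbounded subset of $\kappa^+$.

**Lemma 2.1.** Let $\langle f_\alpha:\alpha<\lambda^+\rangle$ be a $D$-scale in $\prod_i\mu_i$, and let $Z_i\subseteq\mu_i$. Suppose that for unboundedly many $\alpha$ we have $f_\alpha(i)\in Z_i$ for almost all $i$. Then $Z_i$ is unbounded in $\mu_i$ for almost all $i$.

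*Proof.* Otherwise some $h\in\prod_i\mu_i$ satisfies $Z_i\subseteq h(i)$ for almost all $i$. Then $h$ bounds the scale, which is impossible. ∎

**Lemma 2.2.** Let $\kappa$ be an infinite regular cardinal. There are sets $F_\nu(\alpha)\subseteq\alpha+1$, for $\nu<\kappa$ and $\alpha<\kappa^+$, such that:

- **(F1)** $\alpha\in F_\nu(\alpha)$ and $|F_\nu(\alpha)|<\kappa$;
- **(F2)** $F_\nu(\alpha)\subseteq F_\eta(\alpha)$ for $\nu\le\eta$, and $\bigcup_{\nu<\kappa}F_\nu(\alpha)=\alpha+1$;
- **(F3)** if $\xi\in F_\nu(\alpha)$, then $F_\nu(\xi)=F_\nu(\alpha)\cap(\xi+1)$.

*Proof.* We use recursion on $\alpha$. Put $F_\nu(0)=\{0\}$ and $F_\nu(\alpha+1)=F_\nu(\alpha)\cup\{\alpha+1\}$.

For limit $\alpha$, fix an increasing cofinal sequence $\langle\alpha_j:j<\operatorname{cf}\alpha\rangle$. By (F2) and the regularity of $\kappa$, there is a strictly increasing sequence of ordinals $\nu_j<\kappa$ with $\{\alpha_k:k<j\}\subseteq F_{\nu_j}(\alpha_j)$. Put
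$$F_\nu(\alpha)=\{\alpha\}\cup\bigcup\{F_\nu(\alpha_j):\nu_j\le\nu\}.$$
The union has fewer than $\kappa$ terms, which gives (F1). Property (F2) is immediate. By (F3) below $\alpha$, the terms of the union form a chain under end-extension. Each is therefore an initial segment of $F_\nu(\alpha)$, which gives (F3). ∎

## 3. A triangle-free graph for cofinal sets

Fix an infinite regular $\kappa$ and sets $F_\nu(\alpha)$ as in Lemma 2.2. Order $P_\kappa=\kappa\times\kappa^+$ by
$$(\nu,\alpha)\preceq(\eta,\beta)\iff \nu\le\eta\ \text{ and }\ \alpha\in F_\eta(\beta).$$
By (F1)–(F3), this is a partial order in which every set of size less than $\kappa$ has an upper bound.

**Lemma 3.1.** There is a triangle-free graph $G_\kappa$ on $\kappa\times P_\kappa$ with the following property. If $a,b<\kappa$ are distinct and $A,B\subseteq P_\kappa$ are cofinal, then some edge joins $\{a\}\times A$ to $\{b\}\times B$.

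*Proof.* Choose pairwise disjoint stationary sets
$$S_{a,b}\subseteq\{\varepsilon<\kappa^+:\operatorname{cf}\varepsilon=\kappa\},$$
indexed by the ordered pairs of distinct $a,b<\kappa$. For $\beta<\alpha$, join $(a,\nu,\alpha)$ to $(b,\eta,\beta)$ if:

- **(G1)** $a\ne b$ and $\nu\le\eta$;
- **(G2)** the ordinal $\varepsilon=\min(F_\eta(\alpha)\setminus\beta)$ belongs to $F_\nu(\alpha)\cap S_{a,b}$;
- **(G3)** $F_\nu(\alpha)\cap\beta\subseteq F_\eta(\beta)$.

Vertices with the same last coordinate are not joined. Since $F_\nu(\alpha)\subseteq F_\eta(\alpha)$, the ordinal in (G2) also satisfies
$$\varepsilon=\min(F_\nu(\alpha)\setminus\beta).\tag{2}$$

*There are no triangles.* Suppose the vertices $(a_k,\nu_k,\alpha_k)$, $k<3$, form a triangle, with $\alpha_0>\alpha_1>\alpha_2$. Then $\nu_0\le\nu_1\le\nu_2$ and the $a_k$ are distinct. For $j<k$, let $\varepsilon_{jk}\in S_{a_j,a_k}$ be the ordinal in (G2). These three ordinals are distinct, since they lie in disjoint sets.

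If $\varepsilon_{02}\ge\alpha_1$, then (2) gives $\varepsilon_{02}=\varepsilon_{01}$, a contradiction.

If $\varepsilon_{02}<\alpha_1$, then (G3) gives $\varepsilon_{02}\in F_{\nu_1}(\alpha_1)$. So $\varepsilon_{02}$ belongs to both $F_{\nu_2}(\alpha_0)$ and $F_{\nu_2}(\alpha_1)$. By (F3), these sets agree up to and including $\varepsilon_{02}$. Hence
$$\varepsilon_{12}=\min(F_{\nu_2}(\alpha_1)\setminus\alpha_2)=\min(F_{\nu_2}(\alpha_0)\setminus\alpha_2)=\varepsilon_{02},$$
again a contradiction.

*Finding an edge.* For each $\varepsilon\in S_{a,b}$ choose, in this order:

- $(\nu_\varepsilon,\alpha_\varepsilon)\in A$ with $\varepsilon\in F_{\nu_\varepsilon}(\alpha_\varepsilon)$;
- $\gamma_\varepsilon<\varepsilon$ with $F_{\nu_\varepsilon}(\alpha_\varepsilon)\cap\varepsilon\subseteq\gamma_\varepsilon$;
- $(\eta_\varepsilon,\beta_\varepsilon)\in B$ with $\eta_\varepsilon\ge\nu_\varepsilon$ and $\gamma_\varepsilon,\varepsilon\in F_{\eta_\varepsilon}(\beta_\varepsilon)$;
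- $\gamma'_\varepsilon<\varepsilon$ with $F_{\eta_\varepsilon}(\alpha_\varepsilon)\cap\varepsilon\subseteq\gamma'_\varepsilon$.

These choices are possible because $A$ and $B$ are cofinal and $\operatorname{cf}\varepsilon=\kappa$. By Fodor's lemma, $(\nu_\varepsilon,\eta_\varepsilon,\gamma_\varepsilon,\gamma'_\varepsilon)$ has a constant value $(\nu,\eta,\gamma,\gamma')$ on a stationary set. Take $\delta<\varepsilon$ in this set with $\beta_\delta<\varepsilon$, and put $\alpha=\alpha_\varepsilon$ and $\beta=\beta_\delta$. Then
$$\gamma'<\delta\le\beta<\varepsilon\le\alpha.$$
So $\min(F_\eta(\alpha)\setminus\beta)=\varepsilon$, and (G1) and (G2) hold for $(a,\nu,\alpha)$ and $(b,\eta,\beta)$.

Both $F_\eta(\beta_\varepsilon)$ and $F_\eta(\alpha)$ contain $\varepsilon$, and the former contains $\gamma$. So $\gamma\in F_\eta(\alpha)$ by (F3). Also $\gamma=\gamma_\delta\in F_\eta(\beta)$. Therefore
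$$F_\nu(\alpha)\cap\beta\subseteq F_\eta(\alpha)\cap\gamma\subseteq F_\eta(\gamma)\subseteq F_\eta(\beta),$$
which is (G3). ∎

## 4. A triangle-free graph for branching families

In this section $\kappa$ is an infinite cardinal, not necessarily regular.

For $x\in[\kappa^+]^{<\kappa}$, let $\ell(x)<\kappa$ be its order type, and let $\langle x(a):a<\ell(x)\rangle$ be its increasing enumeration. Write $x\trianglelefteq y$ if $x$ is an initial segment of $y$, and $x\lhd y$ if it is a proper one. Write $x<y$ if every element of $x$ is below every element of $y$.

The *derivative* of $\mathcal U\subseteq[\kappa^+]^{<\kappa}$ is
$$\mathcal U'=\{s:\ \forall\gamma<\kappa^+\ \exists u\in\mathcal U\ (s\lhd u\text{ and }\min(u\setminus s)>\gamma)\}.$$
Since $\kappa^+$ is regular, the derivative commutes with unions of at most $\kappa$ families. For $\mathcal X\subseteq[\kappa^+]^{<\kappa}$, define
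$$R_0(\mathcal X)=\{x\in\mathcal X:\exists y\in\mathcal X\ (x\lhd y)\},\qquad R_{r+1}(\mathcal X)=R_r(\mathcal X)'.$$
Every member of $R_r(\mathcal X)$ is an initial segment of a member of $\mathcal X$.

**Lemma 4.1.** Suppose $\kappa^+\nrightarrow[\kappa^+]^2_\kappa$. There is a triangle-free graph $H_\kappa$ on $[\kappa^+]^{<\kappa}$ such that every $\mathcal X$ with $R_4(\mathcal X)\neq\varnothing$ contains an edge.

*Proof.* Fix $c:[\kappa^+]^2\to[\kappa]^2$ taking every value on the pairs from every unbounded set.

Sets of equal order type are not joined. If $\ell(x)<\ell(y)$, join $x$ and $y$ when there are ordinals
$$a_0<a_1<a_2<a_3<a_4=\ell(x)$$
for which the following conditions hold. Here, for $j<4$, we write $x^j=\{x(a):a_j\le a<a_{j+1}\}$ and $y^j=\{y(a):a_j\le a<a_{j+1}\}$.

- **(H1)** $x(a)=y(a)$ for all $a<a_0$.
- **(H2)** $x^0<x^1<y^0<x^2<y^1<x^3<y^2<y^3$.
- **(H3)** $c(\{x(a_0),y(a_0)\})=\{\ell(x),\ell(y)\}$.

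Thus $a_0$ is the first position at which $x$ and $y$ differ. Denote it by $\Delta(x,y)$. Fix witnesses for each edge, and call $a_1,a_2,a_3$ its three *cuts*. By (H2), an element of $y^j$ is below an element of $x^k$ exactly when $k\ge j+2$. So for all $a,b\in[a_0,\ell(x))$,
$$y(b)<x(a)\iff\text{the interval }(b,a]\text{ contains at least two cuts of }xy.\tag{3}$$

*There are no triangles.* Suppose $x,y,z$ form a triangle, with $\ell(x)<\ell(y)<\ell(z)$.

We first show that $\Delta$ has the same value on all three edges. Let $a_0$ be the least of the three values. If they are not all equal, we can name the vertices $u,v,w$ so that $\Delta(u,v)>a_0$. Then $u$ and $v$ agree at all positions up to and including $a_0$, so $\Delta(u,w)=\Delta(v,w)=a_0$. By (H3),
$$\{\ell(u),\ell(w)\}=c(\{u(a_0),w(a_0)\})=c(\{v(a_0),w(a_0)\})=\{\ell(v),\ell(w)\}.$$
This contradicts $\ell(u)\ne\ell(v)$. Hence (3) applies to all three edges at all positions in $[a_0,\ell(x))$.

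Let $p_1<p_2<p_3$ be the cuts of $xz$, and fix $j\in\{1,2\}$. Let $q$ be the largest cut of $yz$ strictly below $p_j$, or $q=a_0$ if there is none.

The interval $(q,p_j]$ contains at most one cut of $yz$, while $(q,p_{j+1}]$ contains at least two cuts of $xz$. Applying (3) to these two edges gives
$$y(p_j)\le z(q)<x(p_{j+1}).$$
By (3) for $xy$, the interval $(p_j,p_{j+1}]$ contains at least two cuts of $xy$. This holds for both $j=1$ and $j=2$, so $xy$ has at least four cuts. That is a contradiction.

*Finding an edge.* For finite increasing sequences of ordinals below $\kappa$, define
$$W(a,b)=\{x\in\mathcal X:\ell(x)=a\text{ and }\exists y\in\mathcal X\,(x\lhd y,\ \ell(y)=b)\},$$
$$W(a_0,\dots,a_n)=\{s\in W(a_1,\dots,a_n)':\ell(s)=a_0\}\qquad(n\ge2).$$
The derivative commutes with unions of $\kappa$ families, so $R_r(\mathcal X)$ is the union of the sets $W(a_0,\dots,a_{r+1})$. We may therefore fix $a_0<\dots<a_5$ and $s\in W(a_0,\dots,a_5)$.

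Put $W_j=W(a_j,\dots,a_5)$ for $j\le4$. Members of $W_j$ have order type $a_j$. For $j<4$, every member of $W_j$ can be end-extended to a member of $W_{j+1}$ by adding a block above any prescribed ordinal below $\kappa^+$.

Recursively choose blocks $u_\xi,v_\xi$, for $\xi<\kappa^+$, such that
$$s\cup u_\xi\in W_1,\qquad s\cup u_\xi\cup v_\xi\in W_2,\qquad s<u_\xi<v_\xi<u_\zeta\quad(\xi<\zeta).$$
There are $\xi<\zeta$ with $c(\{\min u_\xi,\min u_\zeta\})=\{a_4,a_5\}$. Put $x^0=u_\xi$, $x^1=v_\xi$ and $y^0=u_\zeta$.

Now choose $x^2,y^1,x^3,y^2,y^3$ in this order, each above all the blocks chosen before it, so that
$$s\cup x^0\cup\dots\cup x^j\in W_{j+1}\quad\text{and}\quad s\cup y^0\cup\dots\cup y^j\in W_{j+1}\qquad(j<4).$$
Then $x=s\cup x^0\cup\dots\cup x^3$ belongs to $\mathcal X$ and has order type $a_4$. The set $s\cup y^0\cup\dots\cup y^3$ has an end-extension $y\in\mathcal X$ of order type $a_5$. The pair $x,y$ satisfies (H1)–(H3). ∎

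We next give a way to verify the hypothesis $R_4(\mathcal X)\ne\varnothing$.

A *coherent system* on $\kappa^+$ is a map $K:\kappa^+\to[\kappa^+]^{<\kappa}$ such that $\max K(\alpha)=\alpha$, and $K(\xi)=K(\alpha)\cap(\xi+1)$ whenever $\xi\in K(\alpha)$. A set of ordinals is *$\omega$-closed* if it contains the supremum of each of its nonempty countable subsets. Let $\mathcal T(K)$ be the family of those sets $K(\alpha)$ that are $\omega$-closed.

**Lemma 4.2.** Let $K$ be a coherent system on $\kappa^+$. Let $\mathcal U$ be a family of initial segments of members of $\mathcal T(K)$, with $\bigcup\mathcal U$ unbounded in $\kappa^+$. If $t\trianglelefteq u$ for all $u\in\mathcal U$, then $t\trianglelefteq s$ for some $s\in\mathcal U'$.

*Proof.* We first show that for every $\gamma<\kappa^+$,
$$|\{w\cap\gamma:w\in\mathcal T(K)\}|\le\kappa.\tag{4}$$
Suppose $w\cap\gamma$ is nonempty, and let $\delta\le\gamma$ be its supremum. If $\delta\in w$, then $w\cap\gamma=K(\delta)\cap\gamma$.

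If $\delta\notin w$, then $\operatorname{cf}\delta>\omega$, and $w\cap\gamma$ is an $\omega$-closed unbounded subset of $\delta$. Any two traces of this second kind with supremum $\delta$ have unboundedly many common points. By coherence they agree below each common point, so they are equal. Thus each $\delta\le\gamma$ accounts for at most two traces, and (4) follows.

Since $\kappa^+$ is regular, there is a least $a<\kappa$ such that
$$\{u(a):u\in\mathcal U,\ a<\ell(u)\}$$
is unbounded in $\kappa^+$. Necessarily $a\ge\ell(t)$. Choose $\gamma<\kappa^+$ above all values $u(b)$ with $u\in\mathcal U$ and $b<a$.

Whenever $u(a)\ge\gamma$, the set $\{u(b):b<a\}$ equals $u\cap\gamma$ and is one of the traces counted in (4). So a single set $s$ occurs in this way with unboundedly many values of $u(a)$. Then $s\in\mathcal U'$ and $t\trianglelefteq s$. ∎

**Proposition 4.3.** Let $D$ be an ultrafilter on $\theta$. For $i<\theta$, let $\kappa_i$ be an infinite cardinal with $\kappa_i^+\nrightarrow[\kappa_i^+]^2_{\kappa_i}$, and let $K_i$ be a coherent system on $\kappa_i^+$. Suppose $\langle f_\alpha:\alpha<\lambda^+\rangle$ is a $D$-scale in $\prod_i\kappa_i^+$ such that:

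- **(a)** for all $\alpha<\beta$, we have $f_\alpha(i)\in K_i(f_\beta(i))$ for almost all $i$;
- **(b)** for all $\alpha$, the set $K_i(f_\alpha(i))$ is $\omega$-closed for almost all $i$.

Then $N(\lambda^+,\theta)$ holds.

*Proof.* Put $t_\alpha(i)=K_i(f_\alpha(i))$. By (a) and coherence, if $\alpha<\beta$ then $t_\alpha(i)\lhd t_\beta(i)$ for almost all $i$. Our graphs are the pullbacks of $H_{\kappa_i}$ along the maps $\alpha\mapsto t_\alpha(i)$, for $i<\theta$.

Let $X\subseteq\lambda^+$ be unbounded, and put
$$\mathcal X_i=\{t_\alpha(i):\alpha\in X\}\cap\mathcal T(K_i).$$
We prove the following by induction on $r<\omega$:

> For every $\alpha<\lambda^+$, for almost all $i$, there is $u\in R_r(\mathcal X_i)$ with $t_\alpha(i)\trianglelefteq u$.

For $r=0$, choose $\beta,\beta'\in X$ with $\alpha<\beta<\beta'$. For almost all $i$ we have $t_\alpha(i)\lhd t_\beta(i)\lhd t_{\beta'}(i)$, and the last two sets belong to $\mathcal X_i$ by (b). Take $u=t_\beta(i)$.

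Assume the statement for $r$. Fix $\alpha$ and put
$$\mathcal U_i=\{u\in R_r(\mathcal X_i):t_\alpha(i)\trianglelefteq u\}.$$
For each $\beta>\alpha$, the induction hypothesis at $\beta$ shows that $f_\beta(i)\in\bigcup\mathcal U_i$ for almost all $i$. By Lemma 2.1, $\bigcup\mathcal U_i$ is unbounded in $\kappa_i^+$ for almost all $i$. For each such $i$, Lemma 4.2 gives $s\in\mathcal U_i'\subseteq R_{r+1}(\mathcal X_i)$ with $t_\alpha(i)\trianglelefteq s$. This completes the induction.

In particular, $R_4(\mathcal X_i)\neq\varnothing$ for some $i$. By Lemma 4.1, $X$ contains an edge of the $i$-th graph. ∎

## 5. Proofs of Theorems A and B

Let $\lambda$, $\theta$, $\kappa_i$ and $D$ be as in Theorem B. After discarding an initial segment, we may assume that $\kappa_i>\theta^+$ for all $i$.

Fix a $D$-scale $\langle f_\alpha:\alpha<\lambda^+\rangle$ in $\prod_i\kappa_i^+$. Let $F^i_\nu(\xi)$ be the sets given by Lemma 2.2 for $\kappa_i$. By (1), one of the following two cases holds. In each we prove $N(\lambda^+,\theta)$.

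### Case I: $\operatorname{cf}(\prod_i\kappa_i/D)=\lambda^+$

Fix a $D$-scale $\langle g_\xi:\xi<\lambda^+\rangle$ in $\prod_i\kappa_i$, and put
$$q_{\xi,\zeta}(i)=(g_\xi(i),f_\zeta(i))\in P_{\kappa_i}.$$
These functions are cofinal in $\prod_iP_{\kappa_i}$ modulo $D$. To see this, let $q(i)=(\nu_i,\alpha_i)$. First choose $\zeta$ such that $\alpha_i<f_\zeta(i)$ for almost all $i$. For these $i$, choose $\eta_i\in[\nu_i,\kappa_i)$ with $\alpha_i\in F^i_{\eta_i}(f_\zeta(i))$. Then choose $\xi$ such that $\eta_i\le g_\xi(i)$ for almost all $i$. We obtain $q\preceq_Dq_{\xi,\zeta}$.

For each $\beta<\lambda^+$, write $\beta\times\beta$ as an increasing union $\bigcup_{i<\theta}Z^\beta_i$ with $|Z^\beta_i|<\kappa_i$. This is possible because $|\beta\times\beta|\le\lambda$ and $\sup_{j<i}\kappa_j<\kappa_i$. Let $p_\beta(i)\in P_{\kappa_i}$ be an upper bound of $\{q_{\xi,\zeta}(i):(\xi,\zeta)\in Z_i^\beta\}$. Then every $q\in\prod_iP_{\kappa_i}$ satisfies $q\preceq_Dp_\beta$ for all sufficiently large $\beta$.

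It follows that for every unbounded $Y\subseteq\lambda^+$,
$$\{p_\beta(i):\beta\in Y\}\text{ is cofinal in }P_{\kappa_i}\text{ for almost all }i.\tag{5}$$
Otherwise, for almost all $i$ we could choose $q(i)$ lying below no member of this set. Then $q\preceq_Dp_\beta$ would fail for every $\beta\in Y$.

For $j<i<\theta$ we have $f_\beta(j)<\kappa_j^+\le\kappa_i$. So we can pull back the graph $G_{\kappa_i}$ of Lemma 3.1 along
$$\beta\longmapsto(f_\beta(j),p_\beta(i)).$$
Call the resulting graph $G_{j,i}$. This gives $\theta$ triangle-free graphs on $\lambda^+$.

Let $X\in[\lambda^+]^{\lambda^+}$, and put $X_{j,a}=\{\beta\in X:f_\beta(j)=a\}$. There are at most $\lambda$ such sets, so those of size at most $\lambda$ together cover at most $\lambda$ points. Choose two distinct points of $X$ not covered by them, and a coordinate $j$ at which their scale functions differ. This gives $a\ne b$ such that $X_{j,a}$ and $X_{j,b}$ are both unbounded.

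By (5), there is $i>j$ for which both $\{p_\beta(i):\beta\in X_{j,a}\}$ and $\{p_\beta(i):\beta\in X_{j,b}\}$ are cofinal in $P_{\kappa_i}$. By Lemma 3.1, $X$ contains an edge of $G_{j,i}$.

### Case II: $\operatorname{cf}(\prod_i\kappa_i/D)>\lambda^+$

Now every set of $\lambda^+$ functions in $\prod_i\kappa_i$ is bounded modulo $D$. We construct a pointwise nondecreasing sequence $\langle g_\zeta:\zeta<\theta^+\rangle$ in $\prod_i\kappa_i$.

For each pair $\alpha<\beta$, (F2) gives $h\in\prod_i\kappa_i$ with $f_\alpha(i)\in F^i_{h(i)}(f_\beta(i))$ for almost all $i$. Let $g_0$ bound these $\lambda^+$ functions modulo $D$. Then for all $\alpha<\beta$,
$$f_\alpha(i)\in F^i_{g_0(i)}(f_\beta(i))\quad\text{for almost all }i.\tag{6}$$

Suppose $g_\zeta$ is given. The closure of $F^i_{g_\zeta(i)}(f_\alpha(i))$ in the order topology is a subset of $f_\alpha(i)+1$ of size less than $\kappa_i$. By (F2) and regularity, it is contained in $F^i_{h_\alpha(i)}(f_\alpha(i))$ for some $h_\alpha(i)<\kappa_i$. Choose $g_{\zeta+1}\ge g_\zeta$ bounding all the $h_\alpha$ modulo $D$. Then for every $\alpha$,
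$$I_{\alpha,\zeta}=\Big\{i:\ \overline{F^i_{g_\zeta(i)}(f_\alpha(i))}\subseteq F^i_{g_{\zeta+1}(i)}(f_\alpha(i))\Big\}\in D.$$
At limit stages take pointwise suprema.

For $\xi<\kappa_i^+$, define
$$K_i(\xi)=\bigcup_{\zeta<\theta^+}F^i_{g_\zeta(i)}(\xi).$$
This set has size less than $\kappa_i$, because $\kappa_i$ is regular and $\theta^+<\kappa_i$. The union is increasing, so (F3) shows that $K_i$ is a coherent system. By (6), condition (a) of Proposition 4.3 holds.

To check (b), fix $\alpha$. Let $I_\alpha$ be the set of $i$ that belong to $I_{\alpha,\zeta}$ for unboundedly many $\zeta<\theta^+$. There are only $\theta$ indices $i$, so $I_{\alpha,\zeta}\subseteq I_\alpha$ for all sufficiently large $\zeta$. Hence $I_\alpha\in D$.

Let $i\in I_\alpha$. Any nonempty countable subset of $K_i(f_\alpha(i))$ is contained in $F^i_{g_\zeta(i)}(f_\alpha(i))$ for some $\zeta$ with $i\in I_{\alpha,\zeta}$. Its supremum therefore belongs to $K_i(f_\alpha(i))$. This proves (b).

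By Fact 2 and Proposition 4.3, $N(\lambda^+,\theta)$ holds. Theorem B is proved. ∎

**Proof of Theorem A.** Apply Fact 1 to $\aleph_\omega$. After discarding finitely many terms, the resulting cardinals have the form $\mu_n=\kappa_n^+$ with $\kappa_n$ infinite and regular. For any nonprincipal ultrafilter $D$ on $\omega$, we have $\operatorname{cf}(\prod_n\kappa_n^+/D)=\aleph_{\omega+1}$. Theorem B applies. ∎

## 6. Proof of Theorem C

We need the following form of the lifting argument of [5, Theorem 2.1].

**Lemma 6.1.** Let $D$ be an ultrafilter on an infinite cardinal $\theta$, and let $\mu_i$, $i<\theta$, be regular cardinals with $\operatorname{cf}(\prod_i\mu_i/D)=\lambda^+$. If $N(\mu_i,\theta)$ holds for all $i$, then $N(\lambda^+,\theta)$ holds.

*Proof.* Fix a $D$-scale $\langle f_\alpha:\alpha<\lambda^+\rangle$. For each $i$, pull back the graphs witnessing $N(\mu_i,\theta)$ along $\alpha\mapsto f_\alpha(i)$. This gives at most $\theta$ triangle-free graphs. If $X\subseteq\lambda^+$ is unbounded, Lemma 2.1 gives $i$ such that $\{f_\alpha(i):\alpha\in X\}$ has size $\mu_i$. So $X$ contains an edge of one of the pullbacks. ∎

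We also use the following standard results. A set $A$ of regular cardinals is *progressive* if $|A|<\min A$. The set $\operatorname{pcf}(A)$ consists of the cofinalities of the ultraproducts $\prod A/D$.

**Fact 3** (Shelah [9]; see [1, §§2–4]).

- **(i)** If $A$ and $B$ are progressive and $B\subseteq\operatorname{pcf}(A)$, then $\operatorname{pcf}(B)\subseteq\operatorname{pcf}(A)$.
- **(ii)** If $A$ is progressive and $\mu\in\operatorname{pcf}(A)$, there is $B\subseteq A$ with $\max\operatorname{pcf}(B)=\mu$ and $\mu\notin\operatorname{pcf}(A\setminus B)$.
- **(iii)** If $\lambda$ is singular of uncountable cofinality, there is a club $C\subseteq\lambda$ of cardinals, of order type $\operatorname{cf}\lambda$, such that $\prod_{\nu\in C}\nu^+$ has true cofinality $\lambda^+$ modulo the bounded ideal.

**Fact 4** (Todorcevic; see [12, §7.3]). If $\square_\lambda$ holds, there is $\rho:[\lambda^+]^2\to\lambda$ such that, for $\alpha<\beta<\gamma$,
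$$\rho(\alpha,\gamma)\le\max\{\rho(\alpha,\beta),\rho(\beta,\gamma)\},\qquad \rho(\alpha,\beta)\le\max\{\rho(\alpha,\gamma),\rho(\beta,\gamma)\}.$$
Moreover, for $\nu<\lambda$, the set $\{\xi<\beta:\rho(\xi,\beta)\le\nu\}$ is closed in $\beta$ and has size at most $|\nu|+\aleph_0$.

For the rest of this section, let $\theta=\operatorname{cf}\lambda$ and let $D$ be a uniform ultrafilter on $\theta$.

**Proof of C(1).** We use induction on $\lambda$. Write $\lambda=\aleph_\delta$ with $\delta<\lambda$, and fix a regular $\sigma_0$ with $\delta<\sigma_0<\lambda$. The set $E$ of regular cardinals in $(\sigma_0,\lambda)$ is progressive. No cardinal in this interval is a fixed point of the aleph function, so every member of $E$ is a successor cardinal. Put
$$A=\{\nu^+\in E:\nu\text{ is regular or }\operatorname{cf}\nu=\omega\}.$$

For regular $\sigma\in[\sigma_0,\lambda)$, let $A_\sigma=\{\mu\in A:\mu>\sigma\}$. We claim that every $\mu\in E\cup\{\lambda^+\}$ above $\sigma$ belongs to $\operatorname{pcf}(A_\sigma)$.

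We prove this by induction on $\mu$. If $\mu\in A$, use a principal ultrafilter. Otherwise $\mu=\nu^+$ for a singular $\nu$ with $\sigma<\nu\le\lambda$. Fact 1 gives $\mu\in\operatorname{pcf}(E\cap(\sigma,\nu))$. The induction hypothesis and Fact 3(i) then give $\mu\in\operatorname{pcf}(A_\sigma)$, proving the claim.

In particular, $\lambda^+\in\operatorname{pcf}(A_\sigma)$ for every such $\sigma$. Take $B\subseteq A$ as in Fact 3(ii) for $\mu=\lambda^+$. Then $B$ meets every $A_\sigma$, so it is unbounded in $\lambda$.

Choose an increasing sequence $\langle\nu_i^+:i<\theta\rangle$ in $B$, cofinal in $\lambda$, such that either all $\nu_i$ are regular, or all are singular of countable cofinality. By inequality (1) and $\max\operatorname{pcf}(B)=\lambda^+$, we have $\operatorname{cf}(\prod_i\nu_i^+/D)=\lambda^+$.

If the $\nu_i$ are regular, apply Theorem B. Otherwise $N(\nu_i^+,\omega)$ holds for all $i$ by the induction on $\lambda$, and Lemma 6.1 applies. ∎

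**Proof of C(2).** Take any increasing sequence $\langle\kappa_i:i<\theta\rangle$ of regular cardinals cofinal in $\lambda$. By inequality (1) and the definition of $\operatorname{pp}$,
$$\lambda^+\le\operatorname{cf}\Big(\prod_i\kappa_i^+/D\Big)\le\operatorname{pp}(\lambda)\le\lambda^\theta.$$
So Theorem B applies. ∎

**Proof of C(3).** The principle $\square_\lambda$ gives a nonreflecting stationary subset of $\lambda^+$. Hence $\lambda^+\nrightarrow[\lambda^+]^2_\lambda$ by Fact 2. Take $\rho$ from Fact 4 and an increasing sequence $\langle\nu_i:i<\theta\rangle$ cofinal in $\lambda$. Put
$$K_i(\beta)=\{\beta\}\cup\{\xi<\beta:\rho(\xi,\beta)\le\nu_i\}.$$
Each $K_i$ is a coherent system of $\omega$-closed sets on $\lambda^+$. If $\alpha<\beta$, then $\alpha\in K_i(\beta)$ for all sufficiently large $i$. Apply Proposition 4.3 with $\kappa_i=\lambda$ and with the $D$-scale of constant functions $f_\alpha(i)=\alpha$. ∎

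**Proof of C(4).** Take $C$ from Fact 3(iii). The given stationary set contains an increasing sequence $\langle\nu_i:i<\theta\rangle$ of limit points of $C$, cofinal in $\lambda$. Each $\nu_i$ has cofinality less than $\theta$, so $(*_{\nu_i})$ implies $N(\nu_i^+,\theta)$. Also $\operatorname{cf}(\prod_i\nu_i^+/D)=\lambda^+$. Lemma 6.1 applies. ∎

## 7. What remains open

We have not proved $(*_\lambda)$ for every singular cardinal. By Theorem C, the least counterexample, if one exists, is a fixed point of the aleph function of countable cofinality, at which $\operatorname{pp}(\lambda)>\lambda^+$ and $\square_\lambda$ fails. By Theorem B, no cofinal $\omega$-sequence of successors of regular cardinals below it carries a scale of length $\lambda^+$.

The monograph [3, Problem 20.1] states a variant of the Erdős–Hajnal problem in which the domain of the colouring is $\aleph_\omega^{\aleph_0}$. Theorem A gives that variant when $\aleph_\omega^{\aleph_0}=\aleph_{\omega+1}$. We do not settle it in general.
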